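# $E_\infty$-structures on spaces of metrics of positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the entire space $\mathcal R^+(M)$ of positive scalar curvature metrics is an $E_\infty$-space if $M$ has dimension at least $5$ and is nullcobordant in its tangential $2$-type. This follows from a coherent form of the Gromov–Lawson surgery theorem: in an $\infty$-category of manifolds glued along positive scalar curvature cobordisms, all surgeries can be inverted without changing the spaces of metrics. We deduce that diffeomorphisms of closed manifolds act on these spaces by translations, through a Madsen–Tillmann spectrum. We also show that the operad actions given by connected sum and by concatenation are restrictions of the $E_\infty$-structure.

## 1. Introduction

For a compact manifold $M$ we write $\mathcal R^+(M)$ for its space of metrics of positive scalar curvature (psc-metrics), with the $C^\infty$-topology. Three multiplicative structures on such spaces are known. Walsh [Wa2] lets the little $n$-discs operad act on $\mathcal R^+(S^n)$. For $n\ge6$, Ebert and Randal-Williams [ERW2] show that the *invertible* components of $\mathcal R^+(S^n)$, and of certain spaces of metrics on cylinders, form an infinite loop space. Also for $n\geq 6$, Frenck [Fr1] uses a nullcobordism $W$ of $M^n$ in its tangential $2$-type to define a homotopy-commutative $H$-space multiplication $\mu_W$ on $\mathcal R^+(M)$, and an action $\rho_W$ on $\mathcal R^+(N)$ for other manifolds $N$.

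These papers leave three problems open.

- Is the whole space an $E_\infty$-space [ERW2, §1]?
- How are the structures related ([ERW2, §1], [EW, §1], [Fr1, Question 4.7])?
- Does the action of the diffeomorphism group factor through a Madsen–Tillmann spectrum for closed manifolds? The theorem in [ERW2] requires a $2$-connected boundary inclusion, and [Fr2] treats only isotopy classes of diffeomorphisms.

We approach all three through a single theorem. In this introduction we state the results for spin manifolds; the later sections cover all tangential $2$-types.

**Theorem A.** *Let $M$ be a closed connected spin manifold of dimension $n\ge5$ with fundamental group $\pi$, whose class in $\Omega_n^{\mathrm{Spin}}(B\pi)$ vanishes. Then $\mathcal R^+(M)$ is weakly equivalent to an $E_\infty$-space $R$ depending only on $n$ and $\pi$. For every closed connected spin $n$-manifold $N$ with fundamental group $\pi$, the space $\mathcal R^+(N)$ is an $R$-module. If $n\ge6$, these structures refine $\mu_W$ and $\rho_W$.*

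*Remark.* Combine the general version (Theorem 4.1) with [EW, Theorems A and B]. It follows that $\mathcal R^+(M)$ is an $E_\infty$-space for every simply connected closed psc-manifold of dimension at least $5$, except possibly for non-spin manifolds of dimension $8$.

Let us explain where $R$ comes from. Consider compact spin $n$-manifolds with a map to $B\pi$ and a psc-metric on the boundary. They are the objects of a symmetric monoidal $\infty$-category $\mathcal G$, in which a morphism is an embedding together with a psc-metric on its complement. Thus $\mathcal G(\emptyset,W)=\mathcal R^+(W)$. A surgery is a zigzag of two morphisms, which glue in $S^{k-1}\times D^{n-k+1}$ and $D^k\times S^{n-k}$ with their standard metrics. Let $\overline{\mathcal G}$ be obtained by inverting these morphisms for *all* $k$, including those outside the range of the Gromov–Lawson theorem. Our main result says that this does not change the spaces of metrics.

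**Theorem B.** *If $n\ge5$, $W$ is connected and $\pi_1(W)\to\pi$ is an isomorphism, then $\mathcal R^+(W)\to\overline{\mathcal G}(\emptyset,W)$ is a weak equivalence.*

Now $R=\overline{\mathcal G}(\emptyset,\emptyset)$ is an $E_\infty$-space, since it is the endomorphism space of a monoidal unit. A nullcobordant manifold is isomorphic to $\emptyset$ in $\overline{\mathcal G}$, which gives Theorem A.

The invertible components $R^\times$ form an infinite loop space. It governs the action of diffeomorphisms, and this extends the rigidity criterion [Fr1, Theorem C] from single diffeomorphisms to arbitrary families.

**Theorem C.** *Let $N$ be as in Theorem A. Let $E\to X$ be an $N$-bundle over a connected CW complex, with a fibrewise spin structure and a map $E\to B\pi$ that classifies the universal cover of each fibre. Then the associated bundle with fibre $\mathcal R^+(N)$ is induced from a principal $R^\times$-fibration. Its class $o(E)\in[X,BR^\times]$ depends only on the Pontryagin–Thom map $X\to\Omega^\infty(\mathrm{MTSpin}(n)\wedge B\pi_+)$.*

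*If $N$ is nullcobordant over $B\pi$, the following are equivalent: $o(E)=0$; the associated bundle is fibre homotopy trivial; $E$ has a fibrewise psc-metric which is invertible on one fibre.*

Ebert and Wiemeler [EW] conjecture that the homotopy type of a nonempty $\mathcal R^+(N)$ depends only on the dimension and the $2$-type. We obtain a stable version.

**Corollary D.** *If $N$ is as in Theorem A and $\mathcal R^+(N)\neq\emptyset$, then $H_*(\mathcal R^+(N))[\pi_0(R)^{-1}]$ is the homology of the infinite loop space $\Omega BR$.*

In Section 5 we compare $R$ with operad actions defined by gluing.

**Theorem E.** *Let $n\ge5$.*

1. *The action of the little $n$-discs operad on $\mathcal R^+(S^n)$ by connected sums (Section 5.1) is the restriction of the $E_\infty$-structure.*
2. *Let $N^n$ be compact and connected with $2$-connected boundary inclusion $Y\to N$, and suppose that $N$ has a right-stable psc-metric with boundary value $g$. Then $\mathcal R^+(Y\times[0,1])_{g,g}$, with concatenation, is equivalent as an $E_1$-space to the $E_\infty$-space $\mathcal R^+(dN)$ of the double.*

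The second part answers [Fr1, Question 4.7(1)]. Part (2) of that question is answered here only if the two caps are allowed to carry different metrics. We do not decide whether $R=R^\times$, which would follow if concordance implied isotopy. We compare our structure with the one in [ERW2] only on the level of $E_1$-spaces.

The geometric input is Chernysh's theorem [Ch, EF], together with a form of Walsh's cancellation of surgeries [Wa1] that we prove below. The categories of surgery data in Section 3 are modelled on those of Madsen and Weiss [MW]. Improving connectivity by a contractible choice of auxiliary surgeries is an idea from [MW, GRW], applied to psc-metrics in [ERW2]. Perlmutter [Pe] has a related approach through parametrised Morse theory.

## 2. Tangential structures and the gluing category

Throughout, $n\ge5$. We write $\mathrm{Spc}$ for the $\infty$-category of spaces, and all colimits are homotopy colimits.

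Let $\theta\colon B\to BO$ be $2$-coconnected, that is, injective on $\pi_2$ and bijective on higher homotopy groups. We assume that $B$ has finitely many components, each with finitely presented fundamental group. A *$\theta$-structure* on $W$ is a lift $\ell\colon W\to B$ of the stable tangent bundle. We call $W$ *$k$-good* if $\ell$ is $k$-connected; every $W$ is $(-1)$-good. A compact connected manifold is $2$-good for its tangential $2$-type, which is $B\mathrm{Spin}\times B\pi_1(W)$ in the spin case. We use three standard facts.

- **(T1)** The fibre of $\theta$ has no homotopy above degree $1$. So the space of extensions of a $\theta$-structure over a cell is contractible if the cell has dimension at least $3$, and empty or contractible for a $2$-cell.
- **(T2)** For $0\le k\le2$, a $(k-1)$-good manifold can be made $k$-good by finitely many disjoint $\theta$-surgeries on $(k-1)$-spheres [Kr, §3]. A surgery on $S^{-1}$ adds a sphere.
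- **(T3)** Attaching cells of dimension at least $k$, over $B$, preserves $k$-goodness.

Let $W$ be a compact $n$-manifold with a psc-metric $g$ on $\partial W$ and a smooth structure on $\widehat W=W\cup\partial W\times[0,\infty)$. A metric on $\widehat W$ is *cylindrical* if it equals $g+dt^2$ on the end. Let $\mathcal R^+(W)$ be the space of cylindrical psc-metrics. Stretching collars identifies it, up to weak equivalence, with the usual space $\mathcal R^+(W)_g$.

**Definition 2.1.** The topological category $\mathcal G_0$ has these $W$ as objects. A morphism $W\to W'$ is an embedding $e\colon W\to W'$ together with a psc-metric $h$ on $\widehat W'\setminus e(\operatorname{int}W)$, such that $h\cup e_*G$ is smooth and cylindrical for one, hence every, cylindrical metric $G$ on $W$. Morphisms carry the $C^\infty$-topology of the pairs $(e,h\cup e_*G)$ for fixed $G$. Composition is gluing. The stable tangent bundle gives a functor $\mathcal G_0\to\mathrm{Spc}_{/BO}$, and we put
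$$\mathcal G=\mathcal G_0\times_{\mathrm{Spc}_{/BO}}\mathrm{Spc}_{/B}.$$

The objects of $\mathcal G$ thus carry $\theta$-structures, and $\mathcal G\to\mathcal G_0$ is a right fibration. Disjoint union makes $\mathcal G$ symmetric monoidal, and $\mathcal G(\emptyset,W)=\mathcal R^+(W)$.

Fix torpedo metrics $dr^2+f(r)^2g_\circ^{k-1}$ on the discs $D^k$. Here $f$ is concave, $f'(0)=1$, $f=1$ near the boundary, and the scalar curvature is positive if $k\ge3$. The *standard pieces* are the torpedo disc $D^n$ and the products
$$P_k=D^k\times S^{n-k},\qquad Q_k=S^{k-1}\times D^{n-k+1}\qquad(0\le k\le n+1)$$
of a torpedo and a unit sphere. They all have positive scalar curvature, and $\partial P_k=\partial Q_k$. Note that $P_0=S^n$ and $Q_0=\emptyset$.

A *filling* is a morphism $W\to W\cup P$ that closes up boundary components with a standard piece $P$. Its *type* is the dimension of the disc factor of $P$. Up to homotopy, a filling of type $k$ attaches cells of dimensions $k$ and $n$.

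**Theorem 2.2** (Chernysh [Ch]; see [EF]). *The functor $\mathcal R^+$ sends fillings of type at least $3$ to weak equivalences.*

A *surgery of index $k$* consists of an embedding $\phi\colon Q_k\to\operatorname{int}W$ and an extension of the $\theta$-structure from $\partial Q_k$ to $P_k$. It gives two fillings
$$W\longleftarrow W\setminus\phi\longrightarrow W_\phi ,$$
where $W\setminus\phi$ is the complement of $\phi(\operatorname{int}Q_k)$. If $F\colon\mathcal G\to\mathrm{Spc}$ inverts the left one, we get a map $\sigma_\phi\colon F(W)\to F(W_\phi)$. For $F=\mathcal R^+$ and $k\le n-2$ this is the Gromov–Lawson surgery map.

**Lemma 2.3.** *Let $0\le j\le2$ and let $V\to V'=V\cup P_j$ be a filling. Let $\psi$ be a surgery of index $j+1$ on $V'$ whose core sphere meets $0\times S^{n-j}\subset P_j$ transversally in one point. If $F$ inverts all fillings by $D^n$, $Q_j$ and $Q_{j+1}$, then*
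$$F(V)\longrightarrow F(V')\xrightarrow{\ \sigma_\psi\ }F(V'_\psi)$$
*is an equivalence.*

*Proof.* We begin with a model. Give the sphere $\mathbb S_j=Q_j\cup P_j$ the union of the standard metrics. It is round for $j=0$. For $1\leq j\leq 3$ it has the form $dt^2+a^2g_\circ^{j-1}+b^2g_\circ^{n-j}$, $t\in[0,\lambda]$, with $a,b$ concave and $-1\le a'\le0\le b'\le1$. Interpolate linearly from $(a,b)$ to $(r\cos(t/r),r\sin(t/r))$, where $r=2\lambda/\pi$. The curvatures of the coordinate planes,
$$-\frac{a''}a,\quad-\frac{b''}b,\quad\frac{1-a'^2}{a^2},\quad\frac{1-b'^2}{b^2},\quad-\frac{a'b'}{ab},$$
stay nonnegative, and the second becomes positive. So $\mathbb S_j$ is isotopic to the round sphere.

Replacing $Q_j$ by $P_j$ turns $\mathbb S_j$ into $S^j\times S^{n-j}$, with the product of a double torpedo and a round metric. Through product metrics, this is isotopic to the product of a round metric and a double torpedo, which is $Q_{j+1}\cup Q_{j+1}$. Replacing one half by $P_{j+1}$ gives $\mathbb S_{j+1}$.

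For the general case put $V^-=V\cup Q_j$, with the $\theta$-structure given by (T1). By the usual handle cancellation, after an isotopy and an orthogonal reparametrisation of $\psi$, both surgeries take place in a disc $D\subset V^-$. There they agree with the model minus a small disc $D_0$ that avoids both surgeries. Let $D'$ be the result of the first surgery on $D$.

By Theorem 2.2, filling in $D_0$ is bijective on isotopy classes. The model therefore provides psc-metrics $h$ on $D\setminus Q_j$ and $h'$ on $D'\setminus\psi$ such that, relative to the boundary,
$$h\cup Q_j\sim\text{torpedo},\qquad h\cup P_j\sim h'\cup Q_{j+1},\qquad h'\cup P_{j+1}\sim\text{torpedo}.$$
Put $V_0=V^-\setminus\operatorname{int}D$, and view $h$ and $h'$ as morphisms $V_0\to V$ and $V_0\to V'\setminus\psi$. By the first isotopy, $F(h)$ is an equivalence. By the second, the map in the lemma precomposed with $F(h)$ is induced by $h'\cup P_{j+1}$. By the third, this is an equivalence. ∎

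**Corollary 2.4.** *The functor $\mathcal R^+$ inverts every filling between $2$-good objects.*

*Proof.* Types $0$ and $1$ cannot occur, since they destroy injectivity on $\pi_0$ or $\pi_1$. Types at least $3$ are covered by Theorem 2.2.

Let $V'=V\cup P_2$. The circle $S^1\times *\subset\partial V$ is nullhomotopic in $B$, hence in $V$. So $D^2\times *$ extends to a sphere whose other half lies in $V$. As $\pi_2(V)\to\pi_2(B)$ is onto, we can make this sphere nullhomotopic in $B$. Since $n\ge5$, we can embed it, and its normal bundle is then trivial. This gives a surgery $\psi$ as in Lemma 2.3. The map $\sigma_\psi$ is an equivalence because $Q_3$ and $P_3$ have type at least $3$. Hence so is $\mathcal R^+(V)\to\mathcal R^+(V')$. ∎

## 3. Inverting surgeries

Let $\mathcal G\to\overline{\mathcal G}$ be the localisation at all fillings. Fillings are stable under disjoint union with any object, so the localisation is symmetric monoidal [Lu, §4.1.7]. Put $\overline{\mathcal R}(W)=\overline{\mathcal G}(\emptyset,W)$. This is a lax symmetric monoidal functor, and $\iota\colon\mathcal R^+\to\overline{\mathcal R}$ is a monoidal transformation. The general form of Theorem B is the following.

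**Theorem 3.1.** *If $B$ is connected and $W$ is $2$-good, then $\iota\colon\mathcal R^+(W)\to\overline{\mathcal R}(W)$ is an equivalence.*

Call a functor $\mathcal G\to\mathrm{Spc}$ *local* if it inverts all fillings. We will make $\mathcal R^+$ local by taking colimits over surgeries of index $2$, $1$ and $0$, in this order.

### 3.1. Colimits over surgeries

Fix $k\in\{0,1,2\}$. An object of the $\infty$-category $\mathcal K_k(W)$ consists of

- a finite set $S$ and an embedding $\phi\colon S\times Q_k\to\operatorname{int}W$,
- a subset $T\subset S$ and an extension of the $\theta$-structure to $T\times P_k$.

We denote it by $(S,T)$ and put $q(S,T)=(W\setminus\phi)\cup T\times P_k$. So the surgeries in $T$ have been performed, while those in $S\setminus T$ are open holes.

A morphism $(S,T)\to(S',T')$ is given by inclusions $T\subset T'\subset S'\subset S$ compatible with the data. It fills the holes in $S\setminus S'$ by $Q_k$ and those in $T'\setminus T$ by $P_k$. Explicitly, $\mathcal K_k(W)$ is the Segal space whose $p$-simplices consist of a chain
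$$T_0\subset\dots\subset T_p\subset S_p\subset\dots\subset S_0,$$
an embedding of $S_0\times Q_k$ and a structure on $T_p\times P_k$, taken up to relabelling in the sense of homotopy orbits. We define
$$L_kF(W)=\operatorname*{colim}_{\mathcal K_k(W)}F\circ q .$$

To see that this is functorial, form the topological category of all $(W,S,\phi,T)$. A morphism is a morphism $(e,h)$ of $\mathcal G_0$ together with inclusions as above such that $\phi'=e\circ\phi|_{S'}$. The span $W\leftarrow W\setminus\phi\to q(S,T)$ depends functorially on these data. Equip it with $\theta$-structures, and call the resulting $\infty$-category $\mathcal E$. By isotopy extension, the maps $(e,h)\mapsto e\circ\phi$ are fibrations. Hence the projection $p\colon\mathcal E\to\mathcal G$ is a cocartesian fibration with fibres $\mathcal K_k(W)$, and $L_kF$ is the left Kan extension $p_!q^*F$. The objects with $S=\emptyset$ give a natural transformation $F\to L_kF$.

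**Lemma 3.2.** *The category $\mathcal K_k(W)$ is weakly contractible. If $F$ is local, then $F\to L_kF$ is an equivalence.*

*Proof.* The natural transformations $(S,T)\leftarrow(S,\emptyset)\to(\emptyset,\emptyset)$ contract the category. If $F$ is local, then $F\circ q$ inverts all morphisms. ∎

A *complete system* for $W$ is a finite set $A$ of disjoint surgeries of index $k$ whose result $W_A$ is $k$-good. It defines an object $(A,A)$ of $\mathcal K_k(W)$.

**Proposition 3.3.** *Suppose that $F$ inverts all fillings by $Q_k$ and all fillings of $k$-good objects by $P_k$. If $A$ is a complete system for $W$, then $F(W_A)\to L_kF(W)$ is an equivalence.*

*Proof.* Write $\mathcal K=\mathcal K_k(W)$, and let $\mathcal K'$ be the full subcategory on which $q$ is $k$-good. Fillings by $Q_k$ have type at least $4$, so membership in $\mathcal K'$ depends only on $T$. By (T3), it is preserved when $T$ grows. By hypothesis, $Fq$ inverts all morphisms of $\mathcal K'$. We will prove that
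$$\operatorname*{colim}_{\mathcal K'}Fq\longrightarrow\operatorname*{colim}_{\mathcal K}Fq\tag{1}$$
is an equivalence. Applied to the constant functor, this shows that $\mathcal K'$ is weakly contractible. The left side of (1) is therefore $F(W_A)$, as required.

*Step 1. There are pairwise disjoint complete systems $A_1,A_2,\dots$ such that every compact submanifold $Z\subset W$ of dimension at most $1$ misses one of them.*

If $k=0$ or $A=\emptyset$, take copies of $A$. Otherwise choose disjoint small balls $B_i\subset\operatorname{int}D^{n-k+1}$, and let $A_i$ be the restriction of $A$ to $S^{k-1}\times B_i$. Each $A_i$ is isotopic to $A$, hence complete.

We place the balls in a sequence of disjoint cubes. In the $m$-th cube we put them along a planar grid of mesh $\delta$. For a fixed metric on $W$, the resulting systems have mutual distance at least $c\delta$, and there are at least $c\delta^{-2}$ of them, with $c>0$ independent of $\delta$. For small $\delta$, no union of $m$ curves of total length at most $m$ meets them all. Every $Z$ is contained in such a union for large $m$.

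*Step 2. Restricting to data disjoint from some $A_i$.*

For a nonempty finite set $I\subset\mathbb N$ put $A_I=\bigcup_{i\in I}A_i$. Let $\mathcal K_I=\mathcal K_k(W\setminus A_I)$, with its functor to $\mathcal K$, and let $\mathcal K_I'$ be the preimage of $\mathcal K'$.

Fix $S$, and let $U_i\subset\operatorname{Emb}(S\times Q_k,\operatorname{int}W)$ be the open set of embeddings whose cores miss $A_i$. By Step 1 these sets form a cover. Shrinking the disc factor shows that $\bigcap_{i\in I}U_i$ is weakly equivalent to the space of embeddings into the interior of $W\setminus A_I$. Descent for open covers [DI] therefore gives
$$\operatorname*{colim}_I\ \operatorname{Emb}(S\times Q_k,\operatorname{int}(W\setminus A_I))\simeq\operatorname{Emb}(S\times Q_k,\operatorname{int}W).$$
The spaces of $p$-simplices of $\mathcal K_I$ are obtained from those of $\mathcal K$ by pullback along these maps of embedding spaces. The same holds after including a point in the value of $Fq$ at the first vertex. Colimits of spaces commute with pullback, so after geometric realisation we find that
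$$\operatorname*{colim}_I\operatorname*{colim}_{\mathcal K_I}Fq\longrightarrow\operatorname*{colim}_{\mathcal K}Fq\tag{2}$$
is an equivalence. The same holds for $\mathcal K'_I$ and $\mathcal K'$.

*Step 3. Performing the auxiliary surgeries.*

Let $\mathcal J$ be the poset of pairs $J\subset I$ of nonempty finite sets, with an arrow $(I,J)\to(I',J')$ if $J\subset J'\subset I'\subset I$. The functor $(I,J)\mapsto I$ is cofinal, since the pairs with $I\subset I_0$ form a subdivision of a simplex.

Let $\mathcal D$ be the category of triples $(I,J,x)$ with $x=(S,T)\in\mathcal K_I$, and define $\mathcal D'$ using $\mathcal K'_I$. There are three functors $\mathcal D\to\mathcal K$,
$$a=(S,T),\qquad b=(S\amalg A_I,T),\qquad c=(S\amalg A_I,T\amalg A_J),$$
and natural transformations $a\leftarrow b\to c$. All three map $\mathcal D'$ to $\mathcal K'$. Since $J\neq\emptyset$, the functor $c$ maps all of $\mathcal D$ to $\mathcal K'$.

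Consider the square
$$\begin{array}{ccc}\operatorname{colim}_{\mathcal D'}Fqb&\longrightarrow&\operatorname{colim}_{\mathcal D}Fqb\\ \downarrow&&\downarrow\\ \operatorname{colim}_{\mathcal K'}Fq&\longrightarrow&\operatorname{colim}_{\mathcal K}Fq\end{array}$$
whose vertical maps are induced by $b$. They are equivalences by (2) and cofinality, because $Fq$ inverts $b\to a$. The transformation $b\to c$ gives a map from the upper right to the lower left corner making both triangles commute. By the two-out-of-six property, (1) is an equivalence. ∎

### 3.2. Proof of Theorem 3.1

From now on $B$ is connected, with fundamental group $\pi$. Put
$$F_3=\mathcal R^+,\qquad F_k=L_kF_{k+1}\quad(k=2,1,0).$$

**Lemma 3.4.** *The functor $F_2$ inverts every filling by $D^n$, and hence every filling by $Q_1$.*

*Proof.* Such a filling $W\to W'$ is an isomorphism on $\pi_0$ and $\pi_1$. For each component $W_c$, write the kernel of $\pi_1(W_c)\to\pi$ as an increasing union of finitely normally generated subgroups $N_{c,j}$. Put
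$$B_j=\coprod_cB\times_{B\pi}B\bigl(\pi_1(W_c)/N_{c,j}\bigr).$$
This is a tangential structure as in Section 2, for which $W$ and $W'$ are $1$-good.

A $\theta$-surgery of index $2$ lifts to $B_j$ exactly when its circle lies in $N_{c,j}$, and the lift is then unique by (T1). So the categories $\mathcal K_2$ formed over the $B_j$ are full subcategories that exhaust the one formed over $B$. It thus suffices to prove the lemma over $B_j$.

By (T2) there is a complete system $A$ for $W$, and it is also complete for $W'$. Proposition 3.3 applies to $\mathcal R^+$ by Theorem 2.2 and Corollary 2.4. It identifies our map with $\mathcal R^+(W_A)\to\mathcal R^+(W'_A)$, which is an equivalence by Theorem 2.2. ∎

**Proposition 3.5.** *For $0\le k\le3$, the functor $F_k$ inverts every filling between $(k-1)$-good objects. For $k\le 2$, the conclusion of Proposition 3.3 holds for $F_{k+1}$ and surgeries of index $k$.*

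*Proof.* We use downward induction, starting from Corollary 2.4. Let $k\le2$. The functor $F_{k+1}$ inverts all fillings by $Q_k$: by Theorem 2.2 if $k=2$, by Lemma 3.4 if $k=1$, and trivially if $k=0$. By induction it inverts fillings of $k$-good objects by $P_k$. This proves the second assertion.

Let $W\to W'$ be a filling of type $j$ between $(k-1)$-good objects, and choose a complete system $A$ of index $k$ for $W$. In the commutative square
$$\begin{array}{ccc}F_{k+1}(W_A)&\longrightarrow&F_{k+1}(W'_A)\\ \downarrow&&\downarrow\\ F_k(W)&\longrightarrow&F_k(W')\end{array}$$
the left map is an equivalence. If $j\ge k$, then $W'_A$ is $k$-good by (T3). The right and top maps are then equivalences too, and we are done.

Otherwise $j=k-1$, since for $k=2$ a filling of type $0$ would disconnect $W'$. We choose a cancelling surgery $\psi$ of index $k$ in $W'\setminus A$.

- If $k=1$, join the new sphere to the nonempty manifold $W$. For a suitable choice of local orientations this is a $\theta$-surgery.
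- If $k=2$, take a circle that passes once through the new neck. As $\pi_1(W\setminus A)\to\pi$ is onto, it can be chosen nullhomotopic in $B$. A nullhomotopy determines a framing for which this is a $\theta$-surgery.

The manifold $W'_{A\cup\psi}$ differs from $W_A\cup Q_j$ only inside a disc, so it is $k$-good. Thus $A\cup\psi$ is a complete system for $W'$. The zigzag
$$(A,A)\leftarrow(A\cup\psi,A)\to(A\cup\psi,A\cup\psi)$$
in $\mathcal K_k(W')$ factors the right map of the square as
$$F_{k+1}(W'_A)\xrightarrow{\ \sigma_\psi\ }F_{k+1}(W'_{A\cup\psi})\xrightarrow{\ \simeq\ }F_k(W').$$
Lemma 2.3 applies to $F_{k+1}$, by Theorem 2.2 or Lemma 3.4. It shows that the top map followed by $\sigma_\psi$ is an equivalence. Hence the bottom map is an equivalence. ∎

*Proof of Theorem 3.1.* Let $L=L_0L_1L_2$, with its transformation $\eta\colon\mathrm{id}\to L$. By Proposition 3.5, $L\mathcal R^+$ is local. Taking $A=\emptyset$ at each stage shows that $\eta\colon\mathcal R^+(W)\to L\mathcal R^+(W)$ is an equivalence for $2$-good $W$.

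By the Yoneda lemma, both $\mathcal R^+$ and $\overline{\mathcal R}$ corepresent $F\mapsto F(\emptyset)$ on local functors. So $\iota$ is initial among maps from $\mathcal R^+$ to local functors, and $\eta=\beta\iota$ for some $\beta\colon\overline{\mathcal R}\to L\mathcal R^+$. Lemma 3.2 gives a map
$$\gamma\colon L\mathcal R^+\xrightarrow{\ L\iota\ }L\overline{\mathcal R}\simeq\overline{\mathcal R}$$
with $\gamma\eta=\iota$. Then $\gamma\beta\iota=\iota$, and so $\gamma\beta=\mathrm{id}$.

At a $2$-good object, $\beta$ also has a right inverse, because $\beta\iota$ is an equivalence. So $\beta$ is an equivalence there, and hence so is $\iota$. ∎

## 4. The $E_\infty$-structure and the action of diffeomorphisms

Let $R=\overline{\mathcal G}(\emptyset,\emptyset)$. This is an $E_\infty$-space, and each $\overline{\mathcal R}(W)$ is an $R$-module. A morphism $U\amalg V\to W$ in $\overline{\mathcal G}$ induces an $R$-bilinear map $\overline{\mathcal R}(U)\times\overline{\mathcal R}(V)\to\overline{\mathcal R}(W)$.

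A handle decomposition of a $\theta$-cobordism is a sequence of surgeries. So $\theta$-cobordant closed manifolds are isomorphic in $\overline{\mathcal G}$. In particular every closed $N$ is an invertible object, with inverse $-N$. It follows that $r\mapsto r\amalg\mathrm{id}_N$ is an equivalence $R\to\overline{\mathcal G}(N,N)$.

**Theorem 4.1.** *For every $2$-good $N$, the space $\mathcal R^+(N)$ is an $R$-module. If $M$ is closed, $2$-good and $\theta$-nullcobordant, then $\mathcal R^+(M)\simeq R$. For $n\ge6$ and any $\theta$-nullcobordism $W$ of $M$, this equivalence can be chosen to send the unit to $e_W$. It then identifies the multiplication with $\mu_W$, and the action on $\mathcal R^+(N)$ for closed $N$ with $\rho_W$.*

*Proof.* The first two statements follow from Theorem 3.1, since $M\cong\emptyset$ in $\overline{\mathcal G}$.

Frenck's surgery map [Fr2] is computed by passing to a cobordism with handles of index at most $n-2$ and composing the maps $\sigma_\phi$. It is therefore induced by an isomorphism in $\overline{\mathcal G}$. So the neutral element $e_W$ is an isomorphism $\emptyset\to M$, and $r\mapsto r\cdot e_W$ is an equivalence $R\to\mathcal R^+(M)$. The map $\rho_W$ is $R$-bilinear, and it is unital by [Fr1, Proposition 3.8]. Hence, as maps of $r$ and $y$,
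$$\rho_W(r\cdot e_W,y)\simeq r\cdot\rho_W(e_W,y)\simeq r\cdot y.$$
The same argument applies to $\mu_W$, by [Fr1, Theorem 3.1]. ∎

This proves Theorem A. The remaining proofs also work for every tangential $2$-type.

*Proof of Corollary D.* A psc-metric on $N$ is a morphism $g\colon\emptyset\to N$. Regarded as a metric on $-N$, it gives a morphism
$$g'\colon N\to N\amalg-N\cong\emptyset.$$
Both $g'g$ and $gg'$ are multiplication by elements of $\pi_0(R)$. So $g$ induces an isomorphism
$$H_*(R)[\pi_0(R)^{-1}]\cong H_*(\mathcal R^+(N))[\pi_0(R)^{-1}].$$
The left side is $H_*(\Omega BR)$ by the group completion theorem [MS]. ∎

*Proof of Theorem C.* A bundle of closed $\theta$-manifolds defines a map from $X$ to the maximal subgroupoid $\overline{\mathcal G}^{\simeq}$. The component of $N$ is $B\operatorname{Aut}(N)\simeq BR^\times$, and we let $o(E)$ be the resulting class. Since $\iota$ is natural, the bundle of psc-metrics is obtained by composing $o(E)$ with $\overline{\mathcal R}$. This proves the first statement.

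Suppose that $N$ is nullcobordant. If $o(E)=0$, the bundle of psc-metrics is trivial. If it is trivial, it has a section through an invertible component. Such a section stays in the invertible components, which form the principal $R^\times$-fibration classified by $o(E)$. So its existence implies $o(E)=0$.

It remains to factor $o(E)$. Let $\mathrm{Cob}_\theta$ be the category of $n$-dimensional $\theta$-cobordisms, so that $\Omega B\mathrm{Cob}_\theta\simeq\Omega^\infty\mathrm{MT}\theta(n)$ by [GMTW]. For an object $Y$, let $\mathcal H(Y)$ be the following $\infty$-category. Its objects are compact $\theta$-manifolds whose boundary consists of $Y$ and finitely many parametrised holes $\partial P_k$. A morphism fills some of the holes by $P_k$ or $Q_k$ and then applies a diffeomorphism fixing the rest of the boundary. No metrics are involved, so gluing on cobordisms makes $Y\mapsto|\mathcal H(Y)|$ a functor on $\mathrm{Cob}_\theta$.

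If two cobordisms differ by a surgery, the zigzag $C\leftarrow C\setminus\phi\to C_\phi$ gives a homotopy between the maps they induce. The double $C\cup C^{\mathrm{op}}$ is $\theta$-cobordant to a cylinder relative to its boundary [Fr1, Proposition 2.6]. So every cobordism acts by an equivalence, and our functor is a local system on $B\mathrm{Cob}_\theta$. Transporting the empty manifold along loops gives a map
$$\Omega B\mathrm{Cob}_\theta\longrightarrow|\mathcal H(\emptyset)|,$$
which sends a family of closed manifolds, viewed as a family of loops, to that same family.

Finally, the standard metrics define a functor $\mathcal H(\emptyset)\to\mathcal G$ whose morphisms become invertible in $\overline{\mathcal G}$. It induces a map $|\mathcal H(\emptyset)|\to\overline{\mathcal G}^\simeq$. The composite $\Omega^\infty\mathrm{MT}\theta(n)\to\overline{\mathcal G}^\simeq$ is the required factorisation. ∎

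## 5. Comparison with gluing operations

Let $\mathcal O$ be an $E_m$-operad, $m\ge1$. An $\mathcal O$-algebra $W$ in $\mathcal G$ is a coherent way of embedding copies of $W$ into $W$, with psc-metrics on the complements. It makes $\mathcal O$ act on $\mathcal R^+(W)$ by gluing. Its nullary operation is a metric $u\in\mathcal R^+(W)$.

**Proposition 5.1.** *Suppose that $W$ is $2$-good and that $\mathcal R^+(W)$ is equivalent to $R$ as an $R$-module. Then $r\mapsto r\cdot u$ is an equivalence of $\mathcal O$-algebras $R\to\mathcal R^+(W)$, where $\mathcal O$ acts on $R$ through its $E_\infty$-structure.*

*Proof.* The monoidal unit is the initial $\mathcal O$-algebra [Lu, §3.2.1], so $u\colon\emptyset\to W$ is a map of $\mathcal O$-algebras. Applying the lax monoidal functor $\overline{\mathcal R}$ and Theorem 3.1 shows that $r\mapsto r\cdot u$ is one as well.

Let $x$ be a free generator of the module $\mathcal R^+(W)$, and let $*$ be a binary operation. In $\pi_0$ write $u=rx$ and $x*x=sx$. Bilinearity gives $x=u*x=rs\,x$. So $r$ is invertible, and $u$ is a free generator. ∎

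### 5.1. Connected sums

We use a conformally flat version of the connected sum action introduced by Walsh [Wa2]. Proposition 5.1 applies to every action defined by gluing, so the choice of model is one of convenience; we do not compare it point by point with Walsh's.

Let $B=B\mathrm{Spin}$, and give the unit disc $D^n$ the cylindrical end $|x|^{-2}g_{\mathrm{eucl}}$ on $|x|\ge1$. Let $\mathcal O(k)$ be the space of morphisms $\coprod_kD^n\to D^n$ whose embeddings are little discs $x\mapsto a_i+\rho_ix$ and whose metric has the form $v^{4/(n-2)}g_{\mathrm{eucl}}$. These spaces form an operad, and $D^n$ is an $\mathcal O$-algebra in $\mathcal G$.

We claim that $\mathcal O$ is an $E_n$-operad. The psc condition is $\Delta v<0$, so for given discs the admissible $v$ form a convex set. The radii can be decreased continuously, extending $v$ by the cylinder function $|x-a_i|^{-(n-2)/2}$. It therefore suffices to construct $v$ continuously on compact families of centres, for small radii.

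Start with the conformal factor $v_0$ of a torpedo metric. Fix $\delta$ so small that the balls $B_\delta(a_i)$ are disjoint, lie in the interior of $D^n$, and $2v_0<\delta^{-(n-2)/2}$. Add $\varepsilon\sum_i\chi_i|x-a_i|^{2-n}$, where $\chi_i$ is a cutoff function equal to $1$ near $a_i$ and supported in $B_\delta(a_i)$. For small $\varepsilon$ the result is strictly superharmonic. On $B_\delta(a_i)$, replace it by its regularised minimum with $|x-a_i|^{-(n-2)/2}$. This changes nothing near the boundary of the ball, and gives the cylinder function near $a_i$. The claim follows.

The fillings $D^n\to S^n\leftarrow\emptyset$ show that $\mathcal R^+(D^n)\simeq\mathcal R^+(S^n)\simeq R$ as $R$-modules. Proposition 5.1 now gives Theorem E(1).

### 5.2. Concatenation of cylinders

Let $N$, $Y$ and $g$ be as in Theorem E(2), and let $\theta$ be the tangential $2$-type of $N$. Then $Y\times[0,1]$, $N$ and $dN$ are $2$-good, and $dN$ is $\theta$-nullcobordant.

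Let $\mathcal O(k)$ consist of the morphisms $\coprod_kY\times[0,1]\to Y\times[0,1]$ given by orientation-preserving embeddings of intervals and metrics $g+f(t)^2dt^2$ on the gaps. By shrinking the intervals and using convexity in $f$, we see that this is an $E_1$-operad. It acts on $\mathcal R^+(Y\times[0,1])$ by concatenation.

Let $G\in\mathcal R^+(N)$ be right-stable, meaning that gluing it to any cobordism induces a weak equivalence on spaces of psc-metrics. Such metrics exist for suitable $g$ when $n\ge6$ [ERW1, Theorem D]. Gluing in $G$ and $G^{\mathrm{op}}$ is a morphism of $\mathcal G$, and it induces an $R$-linear equivalence
$$\mathrm{cl}_G\colon\mathcal R^+(Y\times[0,1])\longrightarrow\mathcal R^+(dN)\simeq R .$$
So Proposition 5.1 applies and proves Theorem E(2).

**Corollary 5.2.** *Let $n\ge6$, and let $W$ be any $\theta$-nullcobordism of $dN$. There is a metric $G'\in\mathcal R^+(N)$ such that gluing in $G'$ and $G^{\mathrm{op}}$ is an equivalence of $H$-spaces*
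$$\bigl(\mathcal R^+(Y\times[0,1])_{g,g},\mu_{\mathrm{cyl}}\bigr)\longrightarrow\bigl(\mathcal R^+(dN),\mu_W\bigr).$$

*Proof.* The product metric $u$ is a free generator by Proposition 5.1. So $\mathrm{cl}_G(u)=r\cdot e_W$ for some $r\in\pi_0(R^\times)$. Choose $G'$ in the component $r^{-1}\cdot G$. Gluing in $G'$ and $G^{\mathrm{op}}$ is $R$-linear and sends $u$ to $e_W$. It is therefore homotopic to the composite
$$\mathcal R^+(Y\times[0,1])\xleftarrow{\ \simeq\ }R\xrightarrow{\ \simeq\ }\mathcal R^+(dN)$$
of the multiplicative equivalences from Proposition 5.1 and Theorem 4.1. ∎
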